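\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,stmaryrd}
\usepackage[centering,text={15.5cm,23cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\renewcommand{\P}{\mathscr{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\scrS}{\mathscr{S}}
\newcommand{\foX}{\mathfrak{X}}
\newcommand{\foL}{\mathfrak{L}}
\newcommand{\foj}{\mathfrak{j}}
\newcommand{\forr}{\mathfrak{r}}
\newcommand{\fop}{\mathfrak{p}}
\newcommand{\shR}{\mathcal{R}}
\newcommand{\shY}{\mathcal{Y}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
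\newcommand{\sT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lfor}{\llbracket}
\newcommand{\rfor}{\rrbracket}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\kink}{kink}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\emph{#1}}\ }

\begin{document}

\title[Convergence of wall structures]
{Convergence of wall structures and theta functions via period integrals, and
analyticity of toric degenerations with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the wall structure of a proper toric degeneration converges if and
only if finitely many coefficients of its slab functions converge. For log
canonical slab functions it is equivalent that certain period integrals converge.

In particular, for simple singularities the slab functions, the wall crossing
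maps and the theta functions of the canonical Gross--Siebert families converge in
every dimension. This strengthens the analyticity theorem of Ruddat and Siebert
and removes its auxiliary hypotheses. We also extend the non-constant part of
their period formula to cycles that pass through the amoeba, and show that these
periods decide whether the family is analytic.

The main tool is an exponential bound for scattering in affine space, obtained
from the tropical B\'ezout theorem on the space of rooted trees.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{wall structure} prescribes a degenerating family of varieties one order at
a time. The prototype of such a family is the Tate curve, whose equations are
classical theta series and hence converge. In higher dimensions the walls scatter
and their number grows without bound. The reconstruction algorithm of Gross and
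Siebert \cite{GS11} therefore yields a formal scheme, and the theta functions of
\cite{GHS} are formal power series.

Ruddat and Siebert proved two main theorems about these families. The first
computes periods over tropical one-cycles in terms of Ronkin functions
\cite[Theorem~1.7]{RS}. The second, deduced from the first by deformation theory,
concerns the canonical family for simple singularities. It says that the completion
of this family at a closed point of the base is isomorphic to the completion of an
analytic family \cite[Theorems~1.9 and~4.4]{RS}. The isomorphism is abstract, so it
gives no information on the series that define the family.

The main result of this paper is that these series themselves converge, and that
periods are the only obstruction. It applies to consistent wall structures of any
origin, and the singularities need not be simple. The proof is a direct estimate
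and uses no deformation theory.

\subsection{Wall structures and their degenerations}

Let $A$ be the coordinate ring of a smooth affine complex variety $S$, the space of
parameters. The case $A=\CC$ contains all the ideas.

\subsubsection{Tropical manifolds and charts at vertices}
Let $(B,\P,\varphi)$ be a compact connected integral tropical manifold of dimension
$n\ge2$ with a strictly convex multivalued piecewise affine function
\cite[\S1.1]{GS11}. It may have boundary and need not be orientable. We write
$\sigma$ for maximal cells, $\rho$ for codimension one cells not contained in
$\partial B$, and $v$ for vertices. A cell $\tau$ has a tangent lattice
$\Lambda_\tau$, a torus $T_\tau=\Spec\CC[\Lambda_\tau]$ and tangent cones $K_x\tau$.

The open star $W_v$ of $v$ is embedded in $M_\RR$, where $M\simeq\ZZ^n$, affinely on
each cell and with $v=0$. The cone $K_vB$ is convex, and $\varphi$ is represented on
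it by a convex function with slopes $\varphi_\sigma\in M^*$. An \emph{exponent} is a
pair $p=(m,j)\in M\oplus\ZZ$. The letter $m$, with any decoration, denotes the first
component of the equally decorated $p$. Put $t=z^{(0,1)}$ and
\[
\ord_\sigma p=j-\varphi_\sigma(m),\qquad
\ord_xp=\min_{\sigma\ni x}\ord_\sigma p,\qquad
P_x=\{p\mid \ord_xp\ge0,\ m\in K_xB\}.
\]
For $x\notin\partial B$ the minimum is attained at $\sigma$ exactly if
$m\in K_x\sigma$. So $\ord_{x+Tm}p$ is non-increasing in $T$, and it drops when the
ray leaves a maximal cell. We fix an integral linear function $\ell$ that is
positive on $P_v\setminus0$, and Euclidean norms with $|m|\ge1$ on non-zero lattice
vectors.

Gluing data provide characters $\mathbf s_{v\sigma}:\Lambda_\sigma\to A^\times$. They
identify $t^kz^m\in A[\Lambda_\sigma][t]$ with $\mathbf s_{v\sigma}(m)z^p$, where
$\ord_\sigma p=k$. The central fiber $X_0$ is covered by the Cohen--Macaulay schemes
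$V(v)=\Spec A[P_v]/(t)$.

\subsubsection{Walls, slabs and consistency}
The \emph{depth} of $x\in B$ is the codimension of the smallest rational affine
subspace containing it. Points of depth zero are \emph{generic}. A point of depth
one lies on a unique rational hyperplane $H_x$, with primitive normal $d_x$. It is a
\emph{wall point} if it lies in some $\Int\sigma$ and a \emph{slab point} if it lies
in some $\rho$. A \emph{joint} is a point of depth two outside $\partial B$.

\begin{definition}\label{Def: structure}
A \emph{consistent wall structure} $\scrS$ assigns to wall points and slab points,
respectively, series
\[
f_x=\exp\sum_{k\ge1,\,m\ne0}c_{k,m}(x)\,t^kz^m,\qquad
f_x=f_\rho+\sum_{k\ge1,\,m}f_{k,m}(x)\,t^kz^m,
\]
with coefficients in $A$, with $m$ parallel to $H_x$ and with
$f_\rho\in A[\Lambda_\rho]$. Modulo any power of $t$ these are Laurent polynomials,
constant on each of finitely many rational polyhedra and equal to $1$ at the
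remaining wall points. We require the following.
\begin{enumerate}
\item[(W1)] For each vertex $v\in\rho$ the polynomial $f_\rho$ has a term
$a_vz^{m_v}$ with $a_v\in A^\times$, and all its exponents lie in $m_v+K_v\rho$.
Let $f_{x,v}$ be $f_x$ at wall points and $a_v^{-1}z^{-m_v}f_x$ at slab points,
read in the chart at $v$ through a fixed adjacent maximal cell. The
\emph{crossing map}
\[
\theta_x:z^p\longmapsto f_{x,v}^{\,d_x(m)}z^p,
\]
with $d_x$ positive on the side of departure, does not depend on $v$.
\item[(W2)] If $p$ occurs in $f_{x',v}$ for points $x'$ arbitrarily close to
$x\in W_v$, then $p\in P_x$.
\item[(W3)] The crossing maps around each joint in $W_v$ compose to the identity.
\end{enumerate}
\end{definition}

We expand $\log f_{x,v}=\sum_pc_p(x)z^p$ around the constant term $1$, and read (W3)
coefficient by coefficient. To see that this makes sense at a joint $x$, order
exponents lexicographically by
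\begin{equation}\label{Eqn: lex}
\Big(\sum\nolimits_{\sigma\ni x}\ord_\sigma p,\ \ell(p)\Big).
\end{equation}
The non-zero exponents occurring at $x$ are positive. In the monoid they generate,
descending chains are finite and each element has finitely many decompositions.

The structures of \cite[\S2]{GS11} that are consistent to all orders satisfy these
conditions, once constant terms are absorbed into the gluing data. Condition (W1)
says that the log singular locus contains no toric stratum, as in the definition of
a toric degeneration. Nothing else is assumed about $f_\rho$. We denote its Newton
polytope by $\Pi_\rho$. If $d_\tau$ is the inner normal of a facet $\tau$ of $\rho$,
then
\begin{equation}\label{Eqn: Pi}
\Pi_\rho=\{m\mid d_\tau(m-m_v)\ge0\text{ for all facets $\tau\subset\rho$ and
vertices }v\in\tau\}.
\end{equation}

\subsubsection{The formal family and its theta functions}
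For generic $x,x'$ in one maximal cell, the crossing maps along a path compose to
the \emph{transport} $\theta_{x,x'}$. Gluing the rings $A[\Lambda_\sigma]\lfor t\rfor$
and the local models $Z_+Z_-=f_{x,v}t^{\kappa_\rho}$, where $\kappa_\rho$ is the kink
of $\varphi$, deforms $X_0$ away from its strata of codimension two. Taking the
direct image of the structure sheaf gives a flat formal family $\foX$ over
$A\lfor t\rfor$, see \cite{GS11,GHS}. Flatness also follows from
Lemma~\ref{Lem: local theta} below.

For projective gluing data, \cite{GHS} constructs an ample line bundle $\foL$ on
$\foX$ and a basis $\vartheta_b$ of sections of $\foL^d$, $d\ge1$. It is indexed by
the lattice points $b$ of degree $d$ in the cone over $B$. The \emph{structure
constants} are defined by
$\vartheta_{b_1}\vartheta_{b_2}=\sum_{b,k}N^{b,k}_{b_1b_2}t^k\vartheta_b$.

\subsubsection{Convergence}
For a compact set $S_0\subset S$ and $a\in A$ write $|a|=\sup_{S_0}|a|$. A series
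$\sum a_kt^k$ \emph{converges} if for each $S_0$ there is a $C$ with
$|a_k|\le C^{k+1}$.

\begin{definition}
A series $\sum a_{k,m}t^kz^m$ is \emph{tame} if for each $S_0$ there is a $C$ with
\[
a_{k,m}=0\ \text{ for }|m|>C(k+1),\qquad |a_{k,m}|\le C^{k+1}.
\]
The wall structure \emph{converges} if all slab functions $f_x$, and the images
under all transports $\theta_{x,x'}$ of fixed toric coordinates, are tame with a
common constant $C$.
\end{definition}

A tame series is a holomorphic function near $t=0$ on the whole torus.

\subsection{Cycles through the amoeba}

\subsubsection{Ronkin integrals}
Fix a point of $S$. Let $V_\rho=T_\rho\setminus\{f_\rho=0\}$ and let $\Omega_\rho$ be
the toric volume form of $T_\rho$. For $\gamma\in H_{n-1}(V_\rho,\ZZ)$ and a slab
point $x\in\rho$ define the \emph{Ronkin integral}
\[
\shR(\gamma,x)=\int_\gamma\log\big(f_x/f_\rho\big)\,\Omega_\rho .
\]
This is a power series in $t$ whose coefficients are locally defined holomorphic
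functions on $S$. Let $\gamma_v$ be a compact torus orbit on which the term
$a_vz^{m_v}$ dominates $f_\rho$. Up to constants, $\shR(\gamma_v,x)$ is the complex
Ronkin function of \cite{RS}.

Call $f_\rho$ \emph{regular} if at each point of $S$ the forms
$z^m\Omega_\rho/f_\rho$ with $m\in\Pi_\rho\cap\Lambda_\rho$ are linearly independent
in $H^{n-1}(V_\rho,\CC)$. Let $X_\rho$ be the toric variety of $\rho$ and
$Z_\rho\subset X_\rho$ the divisor defined by $f_\rho$.

\begin{proposition}\label{Prop: regular}
The polynomial $f_\rho$ is regular if all lattice points of $\Pi_\rho$ are vertices,
or if $(X_\rho,\partial X_\rho+Z_\rho)$ is log canonical.
\end{proposition}

\begin{proof}
Expanding $1/f_\rho$ at $v$ shows that, for $m\in\Pi_\rho$, the integral
$\int_{\gamma_v}z^m\Omega_\rho/f_\rho$ is non-zero exactly if $m=m_v$. This settles the
first case. In the second case the forms have logarithmic poles on a log resolution,
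and such forms inject into cohomology \cite[3.2.13]{De}.
\end{proof}

\subsubsection{Slab cycles}\label{Par: slab cycles}
Now let $A=\CC$ and let $B$ be oriented, so that $\foX$ has a canonical relative
volume form $\Omega$. For each $\rho$ choose a local model
$Z_+Z_-=f_{x,v}t^{\kappa_\rho}$, with $Z_+$ and $Z_-$ coordinates on the adjacent tori
$T_\sigma$ and $T_{\sigma'}$. Fix the sign of $\Omega_\rho$ by
$\Omega=\dlog Z_+\wedge\Omega_\rho$. With $f_{\rho,v}$ the reduction of $f_{x,v}$
modulo $t$, define
\[
i_+:V_\rho\times\CC^*\to T_\sigma,\ \ Z_+=z,\qquad\quad
i_-:V_\rho\times\CC^*\to T_{\sigma'},\ \ Z_-=f_{\rho,v}/z .
\]
A \emph{slab cycle} is a family of classes
$\Gamma_\rho\in H_{n-1}(V_\rho\times\CC^*,\ZZ)$ with
$\sum_\rho(i_{-*}-i_{+*})\Gamma_\rho=0$ in $\bigoplus_\sigma H_{n-1}(T_\sigma,\ZZ)$.
Sweep each $\Gamma_\rho$ radially through $T_\rho$, from $T_\sigma$ to $T_{\sigma'}$,
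and fill in the boundaries in each $T_\sigma$. This gives an $n$-cycle $\beta$ on
$X_0$. Write $\gamma_\rho$ for the projection of $\Gamma_\rho$ to $V_\rho$.

The tropical one-cycles of \cite{RS} are the case where the $\Gamma_\rho$ lie in
compact torus orbits over the complement of the amoeba. General slab cycles also see
the moduli of $Z_\rho$ for which the amoeba has no hole.

\subsection{Statements of the main results}

\begin{theorem}\label{Thm: convergence}
For a consistent wall structure $\scrS$ the following are equivalent.
\begin{enumerate}
\item $\scrS$ converges.
\item Each $\rho$ contains a slab point $x$ such that $\sum_kf_{k,m}(x)t^k$ converges
for the finitely many lattice points $m$ of $\Pi_\rho$.
\item The Ronkin functions $\shR(\gamma_v,x)$ converge, and condition \textup{(2)}
holds for the lattice points of $\Pi_\rho$ that are not vertices.
\end{enumerate}
If all $f_\rho$ are regular, they are also equivalent to:
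\begin{enumerate}
\item[(4)] All Ronkin integrals $\shR(\gamma,x)$ converge.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Thm: analytic}
Assume that $\scrS$ converges.
\begin{enumerate}
\item There is a proper flat analytic family $\shY$ over a neighborhood of
$S\times\{0\}$ in $S\times\CC$ whose completion along $t=0$ is the analytification of
$\foX$.
\item For projective gluing data, $\foL$ and each $\vartheta_b$ extend holomorphically
to a neighborhood of $X_0$ in $\shY$. For each compact $S_0\subset S$ there is a $C$
with
\[
\big|N^{b,k}_{b_1b_2}\big|\le C^{\,k+\deg b}\qquad\text{for all }b_1,b_2,b,k.
\]
So all structure constants converge on a common neighborhood of $S\times\{0\}$.
\end{enumerate}
\end{theorem}

A divergent wall structure can define an analytic family, because the coordinates on
each $T_\sigma$ can be rescaled by divergent series. The third theorem takes this
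into account.

\begin{theorem}\label{Thm: periods}
Let $A=\CC$ and let $B$ be oriented.
\begin{enumerate}
\item For each slab cycle, the period in the sense of \cite[Appendix~A]{RS} is
\begin{equation}\label{Eqn: period}
\int_\beta\Omega=c_\beta+\sum_\rho\Big(\kappa_\rho\log t\int_{\gamma_\rho}\Omega_\rho
+\shR(\gamma_\rho,x)\Big),\qquad c_\beta\in\CC,
\end{equation}
for any choice of a slab point $x$ in each $\rho$.
\item Assume that $\partial B=\emptyset$ and that all $f_\rho$ are regular. Then $\foX$
is the completion of a proper flat analytic family over a disk with coordinate $t$
if and only if the power series in \eqref{Eqn: period} converges for every slab
cycle.
\end{enumerate}
\end{theorem}

We do not evaluate $c_\beta$. For tropical one-cycles this is done in \cite{RS}.

\subsection{An application and an example}

\subsubsection{The canonical families}
The structures of \cite{GS11} are \emph{normalized}, which means that
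$\shR(\gamma_v,x)=0$ for all $v$ and $x$ \cite[\S3.6]{GS11}. For simple singularities
each $\Pi_\rho$ is an elementary simplex \cite[Definition~1.60]{GS06}. So condition
(3) of Theorem~\ref{Thm: convergence} gives the following.

\begin{corollary}\label{Cor: canonical}
A normalized consistent wall structure converges if all lattice points of all
$\Pi_\rho$ are vertices. In particular, Theorem~\ref{Thm: analytic} applies to the
canonical family \cite{GS11}, \cite[Appendix~A]{GHS} of every compact
$(B,\P,\varphi)$ with simple singularities.
\end{corollary}

Theorem~4.4 of \cite{RS} assumes in addition that $B$ is orientable, that $\partial B$
is an affine manifold and that $c_1(\varphi)\ne0$. It treats the completion at one
point of $S$, whereas here the completion is taken along the whole torus of gluing
data.

\subsubsection{A degenerating quadric}
Let $B$ consist of two standard triangles with a common edge $\rho$, with straight
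boundary at the ends of $\rho$. Then $\Pi_\rho=[0,2]$ and there are no joints on
$\rho$. Every $f=a_0(t)+a_1(t)z+a_2(t)z^2$ with $a_0(0)=a_2(0)=1$ defines a consistent
structure without walls. Hence no lattice point can be omitted in condition (2). For
$f=(1+z)^2+g(t)z$ with $g$ divergent, all Ronkin integrals vanish. So regularity is
needed for condition (4).

\subsection{Relation to other works}
The closest earlier work is \cite{RS}, to which we owe the principle that periods
govern analyticity. Convergence of the normalized slab function for mirrors of toric
Calabi--Yau manifolds follows from \cite{CCLT,La}, and analyticity of a related wall
function is a hypothesis in \cite{vGS}. For mirrors of Looijenga pairs whose boundary
has square zero see \cite{Ba,Mi}. Kontsevich and Soibelman \cite{KS22} study analytic
wall crossing structures on a fixed torus. Integrals like $\shR(\gamma,x)$ appear as
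regulator periods in local mirror symmetry \cite{DK}.

Our proof traces each term of the wall structure backwards through a small region of
a vertex chart. By Appendix~\ref{App}, scattering inside the region costs a factor
$C^{|m|}$ for each entering exponent $m$. The norms of Section~\ref{Sect: bounds} gain
a factor $e^{-cL|m|}$ on entering, with $L$ as large as we please. The only terms
that escape this mechanism are the slab terms with $m\in\Pi_\rho$.

We do not determine the radius of convergence. The method also does not cover
non-compact $B$, or structures without a chart at the vertices, such as those of
\cite{GHK}.


\section{Linear growth of the exponents}
\label{Sect: support}

At a joint $x$ let $\foj$ be the direction of the smallest rational affine subspace
through $x$. For a closed rational half-hyperplane $\forr$ bounded by $\foj$, write
$f_{\forr,v}$ and $c_p(\forr)$ for the values at nearby points of $x+\forr$. An
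exponent on $\forr$ is \emph{incoming} if $m\in\forr$. Otherwise
$\forr=\foj-\RR_{\ge0}m$, and it is \emph{outgoing}.

We often follow a line through a point $x$ of depth one, in a rational direction
parallel to $H_x$. Such a line meets no point of depth greater than two, and it is
transverse to $\foj$ at points of depth two.

\begin{proposition}\label{Prop: support}
There is a constant $C$ with $|m|\le Ck$ whenever $c_{k,m}(x)\neq0$ or
$f_{k,m}(x)\ne0$.
\end{proposition}

Let $x$ be a joint, $\tau$ the smallest cell containing it and $v$ a vertex of $\tau$.
The \emph{generators} at $x$ are the incoming exponents of walls, together with:
\begin{itemize}
\item if $\dim\tau=n-2$, the non-zero incoming exponents of the slab functions
$f_{\forr,v}$;
\item if $\dim\tau=n-1$, all non-zero exponents of $f_{\forr_1,v}$, where $\forr_1$ is a
chosen one of the two halves $\forr_1,\forr_2$ of $\tau$ at $x$.
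\end{itemize}

\begin{lemma}\label{Lem: generators}
Each exponent of a wall or of a slab function at $x$ is a sum of generators. If
$\dim\tau=n-1$, each exponent of $f_{\forr_1,v}-f_{\forr_2,v}$ is such a sum with at
least one summand from a wall.
\end{lemma}

\begin{proof}
Take a counterexample $p$ to the first statement that is minimal for
\eqref{Eqn: lex}. It is not a sum of two or more occurring exponents, so the
coefficient of $z^p$ in (W3) is linear in the coefficients of $z^p$ on the
half-hyperplanes. As $p$ is not a generator, it occurs on only one half-hyperplane.
So its coefficient vanishes, a contradiction.

For the second statement, work in the monoid spanned by the generators, modulo the
ideal generated by those from walls. Outgoing wall exponents lie in this ideal, since
they are not tangent to $\tau$. So (W3) reduces to $f_{\forr_1,v}\equiv f_{\forr_2,v}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop: support}]
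Prescribe rational values at the vertices, and let $\lambda:B\to\RR$ be the largest
extension that is convex on each cell. Write $\lambda_x$ for its slope along $H_x$. We
show by induction on $k\ge1$ that, for a large constant $C_2$ and all $v\in\rho$,
\begin{equation}\label{Eqn: claim}
\begin{aligned}
c_{k,m}(x)\ne0&\ \Longrightarrow\ \lambda_x(m)\le C_2(2k-1),\\
f_{k,m}(x)\ne0&\ \Longrightarrow\ \lambda_x(m-m_v)\le C_2(2k-\tfrac34).
\end{aligned}
\end{equation}
This suffices, since $\lambda|_\sigma$ can be any coordinate function or its negative.
Constants $C$ in this proof do not depend on $C_2$.

\step{Step I: An inequality at joints.}
At a joint $x\in\Int\tau$ let $y$ be a subgradient of $\lambda|_\tau$. If $\dim\tau=n-1$
take $y=\lambda_{\forr_1}$. Use the chart at a vertex $v$ that maximizes $y$ on $\tau$,
and extend $y$ to $M_\RR$ with bounded norm. A bar denotes the image modulo
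$\Lambda_{\tau,\RR}$.

Let $p$ have order $k$ on a half-hyperplane $\forr\subset K_x\sigma$. Assume that $p$ is
outgoing, or that $\dim\tau=n-1$ and $\forr=\forr_1$. Suppose $p=\sum p_i$ with
generators $p_i$ of order $k_i$ on $\forr'_i$. Strict convexity of $\varphi$ gives
\[
g:=k-\sum k_i=\sum(\ord_\sigma p_i-k_i)\ge C^{-1}\sum
\operatorname{dist}\big(\bar m_i,\overline{K_x\sigma}\big).
\]
The cone $\overline{K_x\sigma}$ contains no line and contains $-\sum\bar m_i$. Hence
$\sum|\bar m_i|\le Cg$.

Since $\lambda$ is Lipschitz and $y$ is a subgradient along $\tau$, we have
$\lambda_\forr(m)\le y(m)+C|\bar m|$ and $y(m_i)\le\lambda_{\forr'_i}(m_i)+C|\bar m_i|$.
If $k_i=0$, then $m_i\in K_v\rho$ for some $\rho\supset\tau$. So $m_i$ is within distance
$C|\bar m_i|$ of $K_v\tau$, where $y\le0$. Altogether
\begin{equation}\label{Eqn: joint inequality}
\lambda_\forr(m)\le\sum_{k_i>0}\lambda_{\forr'_i}(m_i)+Cg.
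\end{equation}
Let $r$ be the number of $i$ with $k_i>0$. If $g\ge1$ or $r\ge2$, then all $k_i<k$.
For $C_2\ge C$ the induction hypothesis then gives
\begin{equation}\label{Eqn: born}
\lambda_\forr(m)\le C_2\big(2k-\tfrac34r-g\big)\le C_2(2k-1).
\end{equation}

\step{Step II: Walls.}
Let $c_{k,m}(x)\ne0$ with $x\in\sigma$. Follow $x+Tm$, $T\ge0$, until the coefficient
becomes zero or the ray reaches $\partial\sigma$. The slope of $\lambda$ in direction
$m$ does not decrease on the way. By (W2) we stop outside $\partial B$, hence at a
joint. In the first case $r\ge2$. In the second case $\bar m\ne0$, so $g\ge1$. Now
\eqref{Eqn: born} gives the first line of \eqref{Eqn: claim}.

\step{Step III: Slabs.}
Let $f_{k,m}(x)\neq0$ with $x\in\rho$. We may assume that $|m|$ exceeds a fixed large
number. Choose $\delta>0$ such that the facets of $\rho$ within distance $2\delta$ of any
given point have a common vertex $v$. Move from $x$ in direction $m-m_v$ to a slab
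point at distance between $\delta$ and $2\delta$, and repeat until $\partial\rho$ is hit.
All directions are close to that of $m$, so the number of steps is bounded. Hence
the slope of $\lambda$ in direction $m$ decreases by at most $C$ along the path.

Suppose that $f_{k,m}$ changes along the path, and consider the first joint where it
does. Take for $\forr_1$ the side we come from, and apply the second statement of
Lemma~\ref{Lem: generators}. If $r=1$ and $g=0$, the only generator of positive order
comes from a wall, so \eqref{Eqn: joint inequality} and Step~II give the bound
$C_2(2k-1)$. Otherwise \eqref{Eqn: born} gives it.

If $f_{k,m}$ does not change, the path ends on a facet $\tau\ni v$ with
$d_\tau(m-m_v)<0$. The same inequality holds for all vertices of $\tau$. By (W2) the
endpoint is a joint. The exponent is outgoing there with $g\ge1$, so
\eqref{Eqn: born} applies again.

In both cases $\lambda_x(m-m_v)\le C_2(2k-1)+C$ for all $v\in\rho$. It remains to take
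$C_2\ge4C$.
\end{proof}


\section{Exponential bounds for the coefficients}
\label{Sect: bounds}

We fix a compact set $S_0\subset S$, which may be taken small. Choose $C_0$ such that
passing between the coordinates of a cell and a vertex chart changes the coefficient
of $z^m$ by a factor at most $e^{C_0|m|}$.

A \emph{majorant in direction $m$} is a convex piecewise affine function $\psi$ on
$M_\RR$ with finitely many rational domains of linearity, all invariant under
translation by $\RR m$. Its \emph{size} $\|\psi\|$ is the diameter of its set of
slopes. At a point $x$ of depth one its slope jumps by $\kink_\psi(x)\,d_x$, with
$\kink_\psi(x)\ge0$. We say that $\psi$ \emph{dominates} a coefficient $c$ at $x$ if
$|c(x)|\le\kink_\psi(x)$.

\subsection{A finite system of probes}
On each cell, with $v$ running over its vertices, put
\[
\chi(x)=\min\Big\{\tfrac12\sum\pi_v^2\ \Big|\ \pi_v\ge0,\ \sum\pi_v=1,\
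\sum\pi_vv=x\Big\}.
\]
This defines a continuous function on $B$ that is Lipschitz and strictly convex on
each cell. A \emph{probe} $\alpha$ is a vertex $v$ together with a function
$\lambda_\alpha=(\text{affine})-C_1\varphi$ on $W_v$, where $C_1>0$. We write $y_\alpha$ for
its slope on the cell under consideration, and require:
\begin{itemize}
\item $y_\alpha<0$ on $K_v\sigma\setminus0$, for each $\sigma\ni v$;
\item the set $U_\alpha=\{\chi<\lambda_\alpha\}$ is relatively compact in $W_v$.
\end{itemize}
The intersection of $U_\alpha$ with any cell is convex.

\begin{lemma}\label{Lem: probes}
There are $c>0$ and finitely many probes such that the $U_\alpha$ cover $B$ and the
following holds.
\begin{enumerate}
\item Let $x\in\sigma\setminus U_\alpha$ and $m\in\Lambda_{\sigma,\RR}$, with
$x-\eps m\in\sigma\cap U_\alpha$ for all small $\eps>0$. Then there is a probe $\alpha'$
with $\lambda_{\alpha'}(x)\ge\chi(x)+c$ and
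\begin{equation}\label{Eqn: gain}
y_{\alpha'}(m)\ge y_\alpha(m)+c|m|.
\end{equation}
\item Let $x$ be the barycenter of the vertices of a cell $\tau$, and
$m\in\Lambda_{\tau,\RR}$. Then there is a probe $\alpha'$ with $x\in U_{\alpha'}$ and
$y_{\alpha'}(m)\ge c|m|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $l_0$ be a supporting affine function of $\chi|_\sigma$ at $x$. The minimizer $\pi$
for $x$ minimizes $\frac12\sum\pi_v^2-\sum\pi_vl_0(v)$ over the whole simplex. So
$\pi_v=\max(l_0(v)-a,0)$ for some $a\in\RR$. In particular $x\in W_v$ for every vertex
$v$ that maximizes $l_0$. If $x$ is the barycenter of $\tau$, then $\pi$ is constant on the
vertices of $\tau$, and hence so is $l_0$.

Let $l$ be an affine function close to $l_0$ with a unique maximizing vertex $v$. By
strict convexity, $\{\chi\le l\}\subset\sigma$ is close to $x$, hence lies in $W_v$. The
function $\varphi-\varphi_\sigma$ is positive outside $K_v\sigma$. So
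$l-C_1(\varphi-\varphi_\sigma)$ is a probe for all large $C_1$.

Choose finitely many such $l$ with $l(x)>\chi(x)$, such that the slope of $l_0$ is
interior to the convex hull of their slopes. These conditions are open in $(x,l_0)$.
The pairs $(x,l_0)$ with slope bounded by the Lipschitz constant of $\chi$ form a
compact set that surjects onto $\sigma$. So finitely many probes serve for all these
pairs, with a uniform margin $c$. This proves (2). In the situation of (1) we have
$\chi(x)=\lambda_\alpha(x)$, so the slope of $l_0$ in direction $m$ is at least
$y_\alpha(m)$. This proves (1).
\end{proof}

We fix these probes, with a common $C_1$. For each $\rho$ we also fix a slab point
$x_\rho$ in all the sets $U_\alpha$ that contain the barycenter of $\rho$.

\subsection{The norms}
Let $\mu^{\alpha,\sigma}_{k,m}$ be the infimum of the sizes of the majorants in direction
$m$ that dominate $c_{k,m}$ on $U_\alpha\cap\Int\sigma$. Let $\nu^{\alpha,\rho}_{k,m}$ be the
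supremum of $|f_{k,m}|$ on $U_\alpha\cap\rho$. For $L,s>0$ and an integer $k_0$ put
\[
\bW=\sum_{\alpha,\sigma}\ \sum_{1\le k\le k_0,\,m}\mu^{\alpha,\sigma}_{k,m}\,s^ke^{Ly_\alpha(m)},
\qquad
\bS=\sum_{\alpha,\rho}\ \sum_{1\le k\le k_0,\,m}\nu^{\alpha,\rho}_{k,m}\,s^ke^{Ly_\alpha(m)}.
\]
Both are polynomials in $s$ without constant term. Until \S\ref{Sub: proof}, terms of
order greater than $k_0$ are ignored. Constants $C$ are independent of $L,s,k_0$, and
constants $C_L$ are independent of $s,k_0$. We assume that $L$ is large and that
\begin{equation}\label{Eqn: small}
s+\bW+\bS\le\eps_L,
\end{equation}
where $\eps_L>0$ is sufficiently small and independent of $k_0$.

\subsection{The estimate for walls}
Fix a probe $\alpha$ and work in the chart at its vertex $v$. For $\sigma\ni v$ put
$w_\sigma(p)=s^{\ord_\sigma p}e^{Ly_\alpha(m)}$. By the shape of $\lambda_\alpha$,
\begin{equation}\label{Eqn: weight}
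w_\sigma(p)=\big(se^{C_1L}\big)^{\ord_\sigma p}\,e^{L\tilde y(p)}
\end{equation}
with a linear function $\tilde y$ that does not depend on $\sigma$.

\begin{proposition}\label{Prop: walls}
We have $\bW\le C_Ls$. Moreover, for each $\sigma\ni v$ there are majorants $\Psi_p$ and
$\Psi'_p$ in direction $m$ with the following properties.
\begin{enumerate}
\item $\Psi_p$ dominates $c_p$ at all wall points and slab points of $U_\alpha\cap\sigma$.
The sum $\sum_p\|\Psi_p\|w_\sigma(p)e^{(C_0+1)|m|}$ is arbitrarily small if $L$ is large and
$\eps_L$ is small.
\item $\Psi'_p$ dominates $c_p$ at all wall points of $U_\alpha\cap\sigma$. It also dominates
the outgoing coefficients on $\rho\subset\sigma$ at all joints in $U_\alpha\cap\partial\rho$.
We have $\sum_p\|\Psi'_p\|w_\sigma(p)e^{(C_0+1)|m|}\le C_Ls$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Proposition~\ref{Prop: comparison} on $U_\alpha\setminus\partial B$.

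\step{Step I: The labels.}
A label $i$ has an exponent $p_i$, an order $k_i$, a majorant $\psi_i$ and a weight
$w_i=s^{k_i}e^{Ly_\alpha(m_i)}$. There are three kinds.
\begin{itemize}
\item A \emph{wall label} for each $\sigma$, $\alpha'$, $k\ge1$ and $m\neq0$ satisfying
\eqref{Eqn: gain}. Its majorant dominates $c_p$ on $U_{\alpha'}\cap\Int\sigma$ and has size
at most $Ce^{C_0|m|}\mu^{\alpha',\sigma}_{k,m}$.
\item A \emph{slab label} for each $\rho$, $\alpha'$, $k\ge1$ and $m$ satisfying
\eqref{Eqn: gain}, including $m=0$. Its majorant is $\max(0,d_\rho)$ times the supremum
of $|c_p|$ on $U_\alpha\cap U_{\alpha'}\cap\rho$. Here $d_\rho$ is a primitive normal of $\rho$.
\item An \emph{initial label} of order zero for each term $c_pz^p$ of each
$\log f_{\rho,v}$, with majorant $|c_p|\max(0,d_\rho)$.
\end{itemize}
Labels with zero majorant are discarded. Then only finitely many labels lie below
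any bound on $\ell$, and initial labels have $\ell\ge1$. This gives the finiteness
required in Proposition~\ref{Prop: comparison}.

Put $E=\sum_i\|\psi_i\|w_ie^{(C_0+2)|m_i|}$. By \eqref{Eqn: gain}, the wall labels contribute
at most $Ce^{-cL/2}\bW$ to $E$. The contribution of the initial labels tends to zero as
$L\to\infty$, because $y_\alpha<0$ on $K_v\rho\setminus0$.

For the slab labels fix $\delta>0$ so small that $y=(1-\delta)y_\alpha+\delta y_{\alpha'}$ is
still negative on $K_v\rho\setminus0$, for all $\alpha'$ and $\rho$. Take the supremum of each
coefficient over $U_\alpha\cap U_{\alpha'}\cap\rho$ and use the $\ell^1$-norm with weights
$s^ke^{Ly(m)}$. Then $f_x-f_\rho$ has norm at most $\bS$, by convexity of the exponential.
The expansion of $1/f_\rho$ at $v$ has norm at most $C_L$. So $\log(f_x/f_\rho)$ has norm at
most $C_L\bS$. On the exponents of the labels we have $y(m)\ge y_\alpha(m)+\delta c|m|$. Hence
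the slab labels contribute at most $C_L\bS$, once $\delta cL\ge2C_0+2$.

Thus $E$ is arbitrarily small, and we assume $E\le1/4$.

\step{Step II: The hypotheses.}
Let $\eta=1/(k_0+2)$. Put $o_p(x)=\ord_xp-\eta$ at wall points and $o_p(x)=\ord_xp$ at slab
points. Likewise put $o_i=k_i-\eta$ for wall labels and $o_i=k_i$ for the others.

Let $c_p(x)\neq0$. If $m=0$, then $x$ is a slab point and we take $x'=x$. Otherwise take for
$x'$ a point on $x+\RR_{\ge0}m$ just before this ray leaves $U_\alpha\setminus\partial B$. If it
leaves through $\partial B$, then $c_p(x')=0$ by (W2). Otherwise
Lemma~\ref{Lem: probes}(1) shows that a label dominates $c_p$ at $x'$.

At a joint $x''$ on the segment, an incoming exponent $p_j$ has order $\ord_{x''}p_j$. So the
orders of the factors in a term of \eqref{Eqn: joint} add up to at most
$\ord_{x''}p\le\ord_xp$. If $x$ is a wall point in $\sigma$, then either $x''\in\Int\sigma$ and
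all factors come from walls, or $\ord_{x''}p\le\ord_xp-1$. The same alternative holds at
$x'$. This verifies hypotheses (a) and (b).

For (c), note that the pair (order, $\ell$) decreases lexicographically on passing to a
factor. Indeed, if one factor has the full order, then the others have order zero and
lie in $P_v\setminus0$. In each order, $\ell$ is bounded below.

\step{Step III: Summation.}
Let $\Psi_p$ be the sum of the $\Psi_I$ from Proposition~\ref{Prop: universal} over the
multisets $I$ with $p_I=p$ and $k_I\le\ord_\sigma p$. Let $\Psi_p'$ be the partial sum over
those $I$ that contain a wall label or satisfy $k_I<\ord_\sigma p$. By the choice of
$\eta$, Proposition~\ref{Prop: comparison} gives the stated domination at wall points and
slab points. At a joint $x\in\partial\rho$, an outgoing exponent on $\rho$ has
$\ord_xp<\ord_\sigma p$. Inserting the bounds for the incoming coefficients into
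\eqref{Eqn: joint} shows that $\Psi'_p$ dominates there as well.

By \eqref{Eqn: weight} we have
$w_\sigma(p_I)=(se^{C_1L})^{\ord_\sigma p_I-k_I}\prod_{i\in I}w_i$. So \eqref{Eqn: generating}
bounds the sum in (1) by $12E$, and the sum in (2) by $Ce^{-cL/2}\bW+C_Ls$. Returning to
the coordinates of the cells and summing over $\alpha$ and $\sigma$ gives
\[
\bW\le Ce^{-cL/2}\bW+C_Ls .
\]
For large $L$ this implies $\bW\le C_Ls$, and hence (2).
\end{proof}

\subsection{Transport inside a cell}
Along a segment, a majorant gives little control over walls that are almost parallel
to it. Consistency makes up for this. Write
$\theta_{x,x'}(z^p)=z^p\exp G_{x,x'}(m)$, where $G_{x,x'}(m)$ is linear in $m$. Let
$\bar G=\sum\bar G_pz^p$ be obtained by taking the supremum over $x,x'$ of the norm of each
coefficient. The sign $\ll$ denotes coefficientwise inequality.

\begin{lemma}\label{Lem: transport}
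Let $Q\subset\Int\sigma$ be open and convex, let $x,x'$ range over $Q$, and let $\Psi_p$
dominate $c_p$ on $Q$. Let $w$ be a weight with $w(p+p')\le w(p)w(p')$ and put
$\eps=\sum\|\Psi_p\|w(p)e^{|m|}$. There is a constant $C_Q$, depending only on $Q$, such that
$\sum\bar G_pw(p)\le C_Q\eps$ whenever $C_Q\eps\le1$.
\end{lemma}

\begin{proof}
Fix $x'$. When $x$ crosses a wall with normal $d$, the covector $G_{x,x'}$ jumps by
$\pm d\sum c_pz^p\exp G_{x,x'}(m)$. The jumps are normal to the walls, so
$G_{x,x'}=dF(x)$ for a continuous piecewise affine function $F$ with values in power
series. Along a generic segment with unit direction $\xi$, the variation of
$\partial_\xi F$ is bounded coefficientwise by
\[
V=\sum\|\Psi_p\|\,z^pe^{|m|\bar G}.
\]
Choose a ball of radius $2\delta$ in $Q$ with generic center. Subtract from $F$ the affine
function that agrees with it near the center. Then $|F|\ll V\operatorname{diam}Q$. A line
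meeting the concentric ball of radius $\delta$ has a chord of length at least $2\delta$ in
$Q$, and on this chord $|\partial_\xi F|\ll(1+\operatorname{diam}Q/\delta)V$. At each point the
directions of such lines fill a spherical cap of definite size. So the oscillation of
$dF$ on $Q$ is $\ll C_QV$. Since $G_{x',x'}=0$, we get $\bar G\ll C_QV$. The claim follows
by induction on the order in $t$.
\end{proof}

\subsection{The estimate for slabs}
Say that a facet $\tau$ of $\rho$ \emph{separates} $m$ if $d_\tau(m-m_v)<0$ for $v\in\tau$. By
\eqref{Eqn: Pi}, such a facet exists exactly if $m\notin\Pi_\rho$.

\begin{lemma}\label{Lem: oscillation}
For each $\alpha$ and $\rho$ there are numbers $\delta^\alpha_{k,m}\ge0$ with
$\sum\delta^\alpha_{k,m}s^ke^{Ly_\alpha(m)}\le C_Ls$ that bound the oscillation of $f_{k,m}$ on
$U_\alpha\cap\rho$. If $U_\alpha$ meets a facet of $\rho$ that separates $m$, then
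$\nu^{\alpha,\rho}_{k,m}\le\delta^\alpha_{k,m}$.
\end{lemma}

\begin{proof}
Put $g_x=\log f_{x,v}$, and let $\bar g$ be its coefficientwise supremum on
$U_\alpha\cap\rho$. Let $\|\cdot\|_r$ be the $\ell^1$-norm with weights $w_\sigma(p)e^{r|m|}$. On
exponents tangent to $\rho$ it is the same for both adjacent cells. By
Proposition~\ref{Prop: walls}(1) we have $\|\bar g\|_{C_0+1}\le1$.

Join two slab points $x,x'\in U_\alpha\cap\rho$ by a generic segment. Let $\theta_\pm$ be the
transports along the two sides of this segment, with covectors $G_\pm$.
Lemma~\ref{Lem: transport} and Proposition~\ref{Prop: walls}(2) give
$\|\bar G_\pm\|_{C_0}\le C_Ls$, each in the weight of its own cell. By (W3) we have
$\theta_{x'}\circ\theta_+=\theta_-\circ\theta_x$, modulo exponents of order greater than $k_0$ on
one of the two cells. Evaluating on a monomial $z^\zeta$ with $d_\rho(\zeta)=1$ gives
\[
g_{x'}+\theta_{x'}G_+(\zeta)=G_-(\zeta)+\theta_-g_x .
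\]
Let $[\ \cdot\ ]$ denote the part with exponents tangent to $\rho$. The map $\theta_{x'}$
preserves $d_\rho(m)$ and fixes this part. Hence
\[
g_{x'}-g_x=[G_-(\zeta)]-[G_+(\zeta)]+[\theta_-g_x-g_x].
\]
The last term is $\ll\sum\bar g_pz^p(e^{|m|\bar G_-}-1)$. So $g_{x'}-g_x\ll\Delta$ for a series
$\Delta$, independent of $x$ and $x'$, with $\|\Delta\|_{C_0}\le C_Ls$. Then
$f_{x',v}-f_{x,v}\ll\Delta e^{\bar g}$, which gives the first statement.

Now let $\tau$ be a facet of $\rho$ that meets $U_\alpha$, so that $v\in\tau$. Consider the part of
$g_x$ with $d_\tau(m)<0$, for $x$ near a point of depth two in $U_\alpha\cap\tau$. If
$\tau\subset\partial B$, it vanishes by (W2). Otherwise Proposition~\ref{Prop: walls}(2) bounds
it by a series $\Delta'$ with $\|\Delta'\|_{C_0}\le C_Ls$. The corresponding part of $f_{x,v}$ is
then $\ll\Delta'e^{\bar g}$. Adding these series to the bound for the oscillation gives the
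second statement.
\end{proof}

\begin{proposition}\label{Prop: slabs}
The terms of $\bS$ with $m\notin\Pi_\rho$ add up to at most $C_Ls$. For $m\in\Pi_\rho$ and any slab
point $x\in\rho$, the terms of $\bS$ with this $\rho$ and $m$ add up to at most
$C_L\big(s+\sum_k|f_{k,m}(x)|s^k\big)$.
\end{proposition}

\begin{proof}
A \emph{chain} is a sequence of distinct probes $\alpha=\alpha_0,\dots,\alpha_r$ such that
consecutive sets $U_{\alpha_j}\cap\rho$ overlap. Along a chain,
$\nu^{\alpha,\rho}_{k,m}\le\nu^{\alpha_r,\rho}_{k,m}+\sum_{j<r}\delta^{\alpha_j}_{k,m}$. Any two probes
meeting $\rho$ are joined by a chain. For $m$ in a fixed bounded set, all weights
$e^{Ly_{\alpha_j}(m)}$ agree up to a factor $C_L$. For these $m$ both statements follow, by
ending the chain at a probe that meets a separating facet or contains $x$.

Now let $|m|$ be large, and suppose that $U_\alpha$ meets no separating facet. Follow a ray in
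direction $m-m_v$ from a point of $U_\alpha\cap\Int\rho$, where $v$ is the vertex of $\alpha$. If it
reached $\partial\rho$ inside $U_\alpha$, it would leave $\rho$ through a facet containing $v$, and
this facet would separate $m$. So Lemma~\ref{Lem: probes}(1) applies at the point where
the ray leaves $U_\alpha$. It gives an overlapping probe $\alpha'$ with
\[
y_{\alpha'}(m)-y_\alpha(m)\ge c|m-m_v|-C>0 .
\]
Repeating this produces a chain along which the weights increase. It must end at a
probe that meets a separating facet. Therefore
$\nu^{\alpha,\rho}_{k,m}e^{Ly_\alpha(m)}\le\sum_{\alpha'}\delta^{\alpha'}_{k,m}e^{Ly_{\alpha'}(m)}$, and
Lemma~\ref{Lem: oscillation} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm: convergence}}\label{Sub: proof}
Condition (1) clearly implies the others. Conversely, after shrinking $S_0$, each of
(2), (3) and (4) provides sets $J_\rho\subset\Pi_\rho\cap\Lambda_\rho$ with two properties.
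\begin{itemize}
\item For each lattice point $m\in\Pi_\rho\setminus J_\rho$, the series $\sum_kf_{k,m}(x)t^k$ converges
at some slab point $x\in\rho$.
\item There are cycles $\gamma_j$, $j\in J_\rho$, such that all $\shR(\gamma_j,x_\rho)$ converge and the
matrix $\big(\int_{\gamma_j}z^m\Omega_\rho/f_\rho\big)_{j,m\in J_\rho}$ is invertible on $S_0$.
\end{itemize}
Indeed, take for $J_\rho$ the empty set, the set of vertices and the set of all lattice
points, respectively. For the vertices use the proof of Proposition~\ref{Prop: regular}.

Assume \eqref{Eqn: small}. By Proposition~\ref{Prop: slabs}, the terms of $\bS$ with
$m\notin J_\rho$ add up to at most $C_Ls$. Put $h=f_{x_\rho}-f_\rho$. By Lemma~\ref{Lem: probes}(2),
the $\ell^1$-norm of $h$ with weights $s^ke^{cL|m|}$ is at most $\bS$. Its part with
$m\notin J_\rho$ has norm at most $C_Ls$. For large $L$ we have $|z^m|\le e^{cL|m|}$ on the cycles
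$\gamma_j$. Expanding $\log(1+h/f_\rho)$ and inverting the matrix gives
\[
\sum_k|f_{k,m}(x_\rho)|\,s^k\le C_L(s+\bS^2)\qquad\text{for }m\in J_\rho .
\]
By Propositions~\ref{Prop: walls} and~\ref{Prop: slabs}, we conclude that \eqref{Eqn: small}
implies
\[
\bW+\bS\le C_L(s+\bS^2).
\]
The left side is continuous in $s$ and vanishes at $s=0$. So there is an $s_L>0$, independent
of $k_0$, such that \eqref{Eqn: small} holds for all $s\le s_L$.

Let $k_0\to\infty$. With Proposition~\ref{Prop: support} we obtain
$\mu^{\alpha,\sigma}_{k,m},\nu^{\alpha,\rho}_{k,m}\le C^k$ for some $C$. So the slab functions are
uniformly tame. Adding the majorants for all $\alpha$ shows that
\begin{equation}\label{Eqn: global majorant}
\text{$c_{k,m}$ is dominated on all of $\Int\sigma$ by a majorant of size at most $C^k$.}
\end{equation}
Lemma~\ref{Lem: transport} for $Q=\Int\sigma$ now shows that the transports are uniformly
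tame. \qed

\smallskip
Note that the Ronkin integrals were used only at the points $x_\rho$.


\section{The analytic family and its theta functions}
\label{Sect: analytic}

In this section $\scrS$ converges. We first explain how Appendix~\ref{App} bounds
functions. Let series $a(x)$ be given at the generic points of an open set $U$ in a chart,
related by the crossing maps. On $U\times\RR$ take the products of all walls and slabs with
$\RR$. Add the wall $U\times\{0\}$ with function $\exp(u\,a(x))$, where $u^2=0$ and $u$ counts
as part of the exponent. This structure is consistent at the joints of $U\times\{0\}$.

We apply Proposition~\ref{Prop: comparison} to it. For the old walls and slabs we take
$x'=x$, with majorants that are already known. The new wall gets \emph{special} labels,
whose majorants are multiples of $\max(0,x_{n+1})$, where $x_{n+1}$ is the new coordinate. A
multiset that contributes to $a(x)$ contains exactly one special label.

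\subsection{Local functions}

\begin{lemma}\label{Lem: local theta}
Each monomial $z^q$, $q\in P_v$, lifts to a function on $\foX$ over $V(v)$ whose expansions at
generic points are tame.
\end{lemma}

\begin{proof}
We use the local theta functions of \cite{CPS,GHS}. Replace $\scrS$, order by order, by its
tangent cone at $v$. This is a consistent structure on $K_vB$ with exponents in $P_v$.
Consider families $a(x)=\sum_{p\in P_v}a_p(x)z^p$ related by the crossing maps. Such a family
is determined by its value at one point, which is arbitrary.

Crossing a hyperplane that contains $m$ does not change $a_p$. Hence
$a_p^\infty=\lim_{T\to\infty}a_p(x+Tm)$ does not depend on $x$. The map
$a(x)\mapsto\sum a^\infty_pz^p$ is unitriangular with respect to $\ell$. So there is a unique
family with $\sum a^\infty_pz^p=z^q$.

Trace a non-zero term of $a(x)$ of order $k$ backwards along $m$. At each crossing it arises
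from an earlier term by multiplication with a term of $f_{x',v}^{\,j}$, where $j>0$. At a slab
the order increases by $\kappa_\rho j$ in addition to the order of that term.
Proposition~\ref{Prop: support} therefore gives $|m|\le C(k+1)$, and
$a(x)\in A[\Lambda_\sigma]\lfor t\rfor$ reduces to $z^q$ modulo $t$.

The two expansions at a slab come from one element of the local model. It is the sum of
the terms with $d_\rho\ge0$ on the positive side and the terms with $d_\rho<0$ on the negative
side. Regularity along $\partial B$ holds because $m\in K_vB$. So $a$ is a function on $\foX$ over
$V(v)$.

By \eqref{Eqn: global majorant} and the tameness of the slab functions, $c_p$ is dominated on
$K_vB$ by a majorant of size at most $C^{\ell(p)}$. Apply Proposition~\ref{Prop: comparison} as
explained above, with $o=0$ and with one special label, of exponent $q$. Hypothesis (c)
holds because $\ell$ decreases. Substituting $\eps^{\ell(p_i)}$ with small $\eps$ in
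\eqref{Eqn: generating} gives $|a_p(x)|\le C^{\ell(p)+1}$. For terms of order $k$ we have
$\ell(p)\le C(k+1)$, so $a(x)$ is tame. The uniform bound on transports carries this from
points near $v$ to all generic points.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm: analytic}}
\step{Step I: The family.}
Let $\hat\O$ be the structure sheaf of the analytification of $\foX$. On each $S\times T_\sigma$,
expansion at a generic point identifies $\hat\O$ with $\O\lfor t\rfor$. Let
$\mathcal A\subset\hat\O$ be the subsheaf of sections whose expansions converge near each point
of these tori at which they are defined. It does not depend on the generic points.

Near a point of $V(v)$ choose polynomials $w_1,\dots,w_n$ in the $z^q$ that, together with
coordinates on $S$, give a finite map from a neighborhood onto a polydisk $P$. Since $X_0$ is
Cohen--Macaulay, we may assume that the direct image of $\O_{X_0}$ is free, with a basis $e_j$
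of polynomials. Lift the $w_i$ and $e_j$ to $\mathcal A$ by Lemma~\ref{Lem: local theta}. Over
any open subset of $P$, a section of $\hat\O$ is then uniquely of the form
$a=\sum a_j(w,t)e_j$ with $a_j\in\O_P\lfor t\rfor$.

We claim that $a\in\mathcal A$ if and only if all $a_j$ converge. One direction is clear. Let
$a\in\mathcal A$. Since $X_0$ is reduced, there is a hypersurface $D\subset P$ outside which the
finite map is unramified and its fibers lie in the tori. The inverse function theorem
and Cramer's rule show that the $a_j$ converge near $(P\setminus D)\times\{0\}$. Each point of $P$ is
the center of a small disk whose boundary avoids $D$. The maximum principle on this disk
and its small translates extends the exponential bounds on the coefficients of $a_j$ to a
neighborhood of the point. This proves the claim.

Applied to the products $e_ie_j$, the claim shows that $\mathcal A$ is locally the structure
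sheaf, restricted to $t=0$, of a finite flat cover of a neighborhood of $P\times\{0\}$ in
$P\times\CC$. Its $t$-adic completion is $\hat\O$. On overlaps these germs of analytic spaces are
canonically isomorphic. After shrinking, as in \cite{WB}, they glue to a Hausdorff space
$\shY\supset X_0$ that is flat over $S\times\CC$. Since $X_0\to S$ is proper, a further shrinking
makes $\shY$ proper over a neighborhood of $S\times\{0\}$. This proves (1).

\step{Step II: Theta functions.}
Let $b_0$ have degree $d$. The expansions
$\vartheta_{b_0}(x)=\sum a_{k,b}(x)t^kz^b$ have exponents $b\in\Lambda_\sigma\oplus\ZZ$ of degree $d$.
They are related by the crossing maps of the cone over $\scrS$. From the definition by
broken lines \cite{GHS} we need only the following.
\begin{itemize}
\item Finitely many exponents occur in each order.
\item If $x+Tb$ eventually stays in the cone over one cell, then $a_{k,b}(x+Tb)$ is eventually
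zero, unless $(k,b)=(0,b_0)$. In that case it is a unit given by the gluing data, and
this unit and its inverse have size at most $C^d$.
\item If $x+Tb$ hits the cone over $\partial B$, then $a_{k,b}$ vanishes just before.
\end{itemize}
Enlarge $C_0$ to cover the gluing data on the cone. Extend $\varphi$ and the $\lambda_\alpha$
homogeneously, write $\lambda_\alpha^\sigma$ for the linear function defined by $\lambda_\alpha$ over
$\sigma$, and put
\[
\bT=\sum_{\alpha,\sigma}\ \sum_{k\le k_0,\,b}\ \sup_{U_\alpha\cap\sigma}|a_{k,b}|\;
s^ke^{L\lambda^\sigma_\alpha(b)} .
\]
Take $L$ large and $s\le s_L$. We apply Proposition~\ref{Prop: comparison} on the cone over
$U_\alpha\setminus\partial B$, with $o$ the order.

For the old walls and slabs use Proposition~\ref{Prop: walls}(1). To extend $\Psi_p$ to the
cone, take the maximum of the homogenizations of those affine pieces that meet a fixed
ball containing $U_\alpha$. This multiplies sizes by at most $C$.

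Suppose that $x+Tb$ leaves the cone over $U_\alpha$ above a point $x_1\in\sigma$. Apply
Lemma~\ref{Lem: probes}(1) to $m=b-dx_1$. It gives a probe $\alpha'$ with $x_1\in U_{\alpha'}$ and
\[
\lambda^\sigma_{\alpha'}(b)-\lambda^\sigma_\alpha(b)\ge cd+c|m|\ge c'|b|,
\]
where $c'>0$ is independent of $d$. For all $\sigma,\alpha',k,b$ with
$\lambda^\sigma_{\alpha'}(b)-\lambda^\sigma_\alpha(b)\ge c'|b|$, introduce a special label of size
$\sup_{U_{\alpha'}\cap\sigma}|a_{k,b}|$. Add special labels for $z^{b_0}$. Hypothesis (b) holds as
before. Hypothesis (c) holds because the order increases strictly at every bend and at
every slab. Now \eqref{Eqn: weight} and \eqref{Eqn: generating} give
\[
\bT\le Ce^{-c'L/2}\,\bT+C_L^{\,d},
\]
with constants independent of $d$ and $k_0$. So $\bT\le 2C_L^{\,d}$ for large $L$.

By the second property above, $N^{b,k}_{b_1b_2}$ is, up to a unit from the gluing data, the
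coefficient of $t^kz^b$ in $\vartheta_{b_1}(x)\vartheta_{b_2}(x)$ for $x$ close to the ray through
$b$. Hence $|N^{b,k}_{b_1b_2}|\le s^{-k}C_L^{\deg b}$.

Finally, $L$ can be arbitrarily large. So by Lemma~\ref{Lem: probes}(2), the expansion of
$\vartheta_{b_0}$ near the barycenter of $\sigma$ converges near each point of $S\times T_\sigma$. The
section $\vartheta_v$ trivializes $\foL$ over $V(v)$, and we conclude that
$\vartheta_{b_0}/\vartheta_v^d\in\mathcal A$. This proves (2). \qed


\section{Periods over slab cycles}
\label{Sect: periods}

\subsection{The period formula}
We recall the finite order periods of \cite[Appendix~A]{RS}. The cycle is cut into chains in
charts of two types: products with $\Spec\CC[t]/(t^{k+1})$, and products with $zw=t^\kappa$. The
period is the sum of the integrals in these charts and of interpolation integrals along
homotopies between the charts. For $\Omega$ it is independent of the choices up to a constant.
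If the family and the form are analytic, it agrees to each order with the true period,
which has the form $g\log t+h$ with $g,h$ holomorphic at $t=0$.

\begin{proof}[Proof of Theorem~\ref{Thm: periods}(1)]
On $T_\sigma$ use the chart at one generic point. There $\Omega$ does not depend on $t$, so the
contribution is a constant.

Along $V_\rho$ use $z=Z_+$ and $w=Z_-/f_{x,v}$. By the K\"unneth formula,
$\Gamma_\rho=\gamma_\rho\times\{1\}+\gamma_\rho'\times S^1$. The chains swept out by the two summands are
the two kinds allowed in \cite{RS}. Since $\Omega=\dlog z\wedge\Omega_\rho$, they contribute
$\kappa_\rho\log t\int_{\gamma_\rho}\Omega_\rho$ and $0$.

Each change of chart is a composition of maps $\exp X$, where $X$ is a vector field that
preserves $\Omega$ and vanishes at $t=0$. Take the flow of $X$ as the homotopy. The interpolation
integral over a cycle $\Gamma$ is then $\int_\Gamma\iota_X\Omega$. For a wall, $\iota_X\Omega$ is a sum of
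closed forms of non-zero weight under the torus, hence exact. What remains is the passage
from $Z_-=f_{x,v}w$ to $Z_-=f_{\rho,v}w$. Since $\Omega=-\dlog Z_-\wedge\Omega_\rho$, it contributes
$\shR(\gamma_\rho,x)$.
\end{proof}

\subsection{Periods detect analyticity}

\begin{proof}[Proof of Theorem~\ref{Thm: periods}(2)]
Suppose that $\foX$ is the completion of an analytic family. The form $\Omega$ generates the
relative dualizing sheaf of $\foX$. By the theorem on formal functions there is an analytic
generator $g(t)\Omega$, with $g\in\CC\lfor t\rfor^\times$. Its integral over a compact torus orbit in
$T_\sigma$ is $(2\pi\sqrt{-1})^ng$, so $g$ converges. Hence $\Omega$ is analytic and its periods
converge.

Conversely, assume that the periods converge. Put
\[
H=\bigoplus_\rho H^{n-1}(V_\rho,\CC),\qquad
r=\big(\log(f_{x_\rho}/f_\rho)\,\Omega_\rho\big)_\rho\in H\otimes t\CC\lfor t\rfor .
\]
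Let $H_0\subset H$ be the annihilator of all slab cycles. Since $H$ is finite-dimensional,
\eqref{Eqn: period} shows that $r+r_0$ converges for some $r_0\in H_0\otimes t\CC\lfor t\rfor$. By
duality there are $\xi_\sigma\in\Lambda_\sigma^*\otimes t\CC\lfor t\rfor$ such that the component of $r_0$
at $\rho$ pulls back to
\[
i_-^*\iota_{\xi_{\sigma'}}\Omega-i_+^*\iota_{\xi_\sigma}\Omega\ \in\
H^{n-1}(V_\rho\times\CC^*,\CC)\otimes t\CC\lfor t\rfor .
\]
This class has no $\dlog z$ component. Restriction to $\gamma_v\times S^1$ therefore shows that
$\xi_\sigma$ and $\xi_{\sigma'}$ have a common restriction $\xi$ to $\Lambda_\rho$. Thus
$\xi_{\sigma'}-\xi_\sigma=a\,d_\rho$ in the chart at $v$, with $d_\rho$ positive on $\sigma$. From the formulas
for $i_\pm$, the class equals $(a+\partial_\xi\log f_{\rho,v})\,\Omega_\rho$.

Now conjugate all crossing maps by the rescalings $z^m\mapsto e^{\xi_\sigma(m)}z^m$ of the maximal
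cells. The result is a consistent wall structure with the same $f_\rho$ and an isomorphic
formal family. Its slab functions are $e^ae^{\partial_\xi}f_{x,v}$. The form
$(\partial_\xi g)\Omega_\rho$ is exact for every regular function $g$ on $V_\rho$. Hence in cohomology
\[
\frac{d}{d\eps}\log\big(e^{\eps a}e^{\eps\partial_\xi}f_{x,v}\big)\,\Omega_\rho
=(a+\partial_\xi\log f_{\rho,v})\,\Omega_\rho .
\]
So the new structure has $r+r_0$ in place of $r$, and all its Ronkin integrals at the points
$x_\rho$ converge. By \S\ref{Sub: proof} it converges, and Theorem~\ref{Thm: analytic} applies.
\end{proof}


\begin{appendix}

\section{Majorants for scattering in affine space}
\label{App}

We work in $M_\RR$, with exponents $p$ in a lattice mapping to $M$ by $p\mapsto m$. Crossing a
wall with coefficients $c_p$ acts by $\exp(\sum c_pz^p\partial_d)$, where
$\partial_dz^p=d(m)z^p$ and the primitive normal $d$ is positive on the side of departure. All
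$m$ are parallel to the wall, and $m=0$ is allowed. The basic commutator is
\begin{equation}\label{Eqn: bracket}
[z^{p_1}\partial_{n_1},z^{p_2}\partial_{n_2}]=z^{p_1+p_2}\partial_{N},\qquad
N=n_1(m_2)\,n_2-n_2(m_1)\,n_1 .
\end{equation}

\begin{lemma}\label{Lem: joint}
At a consistent joint, for $m\notin\foj$,
\begin{equation}\label{Eqn: joint}
c_p(\foj-\RR_{\ge0}m)=c_p(\foj+\RR_{\ge0}m)+\sum_{r\ge2}\frac1{r!}\sum
\mathsf N\big((\forr_j,m_j)_j\big)\prod_{j=1}^rc_{p_j}(\forr_j).
\end{equation}
The inner sum runs over incoming pairs $(\forr_j,p_j)$ with $\sum p_j=p$. The numbers
$\mathsf N\ge0$ are symmetric and depend only on the $(\forr_j,m_j)$. The same holds modulo
any monomial ideal.
\end{lemma}

\begin{proof}
Project to the plane $M_\RR/\foj$, and write $\bar m$ for the image of $m$. If no exponent has
$\bar m=0$, this is \cite[Theorem~2.8]{GPS}. That theorem expresses the outgoing coefficients
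of a planar diagram as such a sum, with $\mathsf N$ a positively weighted count of tropical
curves. With our conventions the sign is checked from \eqref{Eqn: bracket}: two crossing
lines with positive coefficients emit a positive ray in direction $-\bar m_1-\bar m_2$.

In general, by \eqref{Eqn: bracket}, the fields $z^p\partial_d$ with $\bar m\ne0$ and $d(\bar m)=0$ span
an ideal with abelian quotient. So for each exponent $q$ tangent to $\foj$ the coefficients
$c_q(\forr)$ are balanced. They are the kinks of a piecewise linear function $\psi_q$ on the
plane. Conjugate in each sector by $\exp(\sum_qz^q\partial_{d\psi_q})$. This removes these
exponents. It multiplies an incoming term $z^p$ by $\exp(\sum z^q\psi_q(\bar m))$ and an outgoing
one by $\exp(-\sum z^q\psi_q(-\bar m))$. So each term of the previous formula acquires the factor
\[
\exp\sum\nolimits_qz^q\Big(\psi_q(-\bar m)+\sum\nolimits_j\psi_q(\bar m_j)\Big).
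\]
The vectors $-\bar m,\bar m_1,\dots,\bar m_r$ are the edges of a convex polygon, which we place
around the origin. By summation by parts, the bracket is a linear combination of the
$c_q(\forr)$ whose coefficients are values of the support function of the polygon. These are
non-negative.
\end{proof}

Consider labels $i$, each with an exponent $p_i$ and a majorant $\psi_i$ in direction $m_i$. For
a non-empty finite multiset $I$ of labels, the subscript $I$ on $p$, $m$, $k$ or $o$ denotes the
sum over $I$.

\begin{proposition}\label{Prop: universal}
There is a consistent structure on $M_\RR$ over $\RR\lfor u_i\rfor$ with terms
$\bar c_I(x)u^Iz^{p_I}$, such that $\bar c_{\{i\}}=\kink_{\psi_i}$ and $\bar c_I\ge0$. Each $\bar c_I$ is
dominated by a majorant $\Psi_I$ in direction $m_I$, and
\begin{equation}\label{Eqn: generating}
\sum_I\|\Psi_I\|\,u^I\ \ll\ 3\sum_{r\ge1}\Big(2\sum_ie^{|m_i|}\|\psi_i\|\,u_i\Big)^r .
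\end{equation}
\end{proposition}

\begin{proof}
As in \cite{GPS}, replace each $u_i$ by a sum of variables with square zero. It then suffices
to treat sets $J$ of $r$ distinct labels, and to show
\begin{equation}\label{Eqn: Bezout}
\|\Psi_J\|\le2^r\Big(1+\sum_{j\in J}|m_j|\Big)^r\prod_{i\in J}\|\psi_i\| .
\end{equation}
Indeed, $a^r\le r!\,e^a$ then gives \eqref{Eqn: generating}.

\step{Step I: Existence.}
This is the usual induction, compare \cite{KS06,GS11,AG}. The corner locus of $\psi_i$ is
balanced, which settles $r=1$. Let $r\ge2$, and assume the walls for all proper subsets of $J$
are constructed. The product around a codimension two cell $\mathfrak c$ is a central element
$\exp(u^Jz^{p_J}\partial_{\delta(\mathfrak c)})$. The covectors $\delta(\mathfrak c)$ form a polyhedral
cycle, because the loops around a codimension three cell compose to the trivial loop.

The central element lies in the ideal from the proof of Lemma~\ref{Lem: joint}. So
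$\delta(\mathfrak c)=0$ if $m_J$ is tangent to $\mathfrak c$, and otherwise $\delta(\mathfrak c)$ is normal to
$\mathfrak c+\RR m_J$. Add the walls $\mathfrak c-\RR_{\ge0}m_J$ with covectors $\delta(\mathfrak c)$ and the
appropriate signs. Their lateral boundaries cancel since $\delta$ is a cycle, so the result is
consistent.

On each generic line in direction $m_J$, the coefficient $\bar c_J$ vanishes far out in direction
$m_J$. By \eqref{Eqn: joint} it is therefore uniquely determined, and it increases in
direction $-m_J$. Its limit in that direction is the cycle formed by the cylinders
$\mathfrak c+\RR m_J$. This cycle is balanced and non-negative, so it is the corner locus of a
majorant $\Psi_J$ that dominates $\bar c_J$.

\step{Step II: Generic translations.}
Replace each $\psi_i$ by a translate. Passing to the recession cones of all walls gives a
consistent structure, as one sees by dilating loops. By uniqueness, that structure does
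not depend on the translations. It determines the recession function of $\Psi_J$, and hence
$\|\Psi_J\|$. So we may assume that the translations are generic.

Consider rooted binary trees $\sT$ with leaves $J$, with a facet $F_i$ of the corner locus of
$\psi_i$ chosen for each leaf. Let $n_i$ be the jump of the slope of $\psi_i$ along $F_i$. For a leaf
put $\fop_\sT=F_i$ and $N_\sT=n_i$. For a tree with branches $\sT_1,\sT_2$ put
\[
\fop_\sT=(\fop_{\sT_1}\cap\fop_{\sT_2})-\RR_{\ge0}m_\sT,\qquad
N_\sT=N_{\sT_1}(m_{\sT_2})N_{\sT_2}-N_{\sT_2}(m_{\sT_1})N_{\sT_1}.
\]
Trees with $N_\sT=0$ are discarded. Translating all leaves of $\sT$ by one vector translates
$\fop_\sT$. So for almost all translations, polyhedra with disjoint sets of leaves meet
transversally, together with all their faces. Then only crossings of two walls contribute
to \eqref{Eqn: joint}. By \eqref{Eqn: bracket} and induction, the walls for $J$ are the $\fop_\sT$,
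with covectors $\pm N_\sT$.

Fix a unit vector $\xi$ and a generic line $x_0+\RR\xi$, far out in direction $-m_J$. The width in
direction $\xi$ of the set of slopes of $\Psi_J$ is $\sum|N_\sT(\xi)|$. The sum runs over the trees
for which $\fop_\sT$ meets the line.

\step{Step III: Tropical B\'ezout.}
A point $x_0+a\xi\in\fop_\sT$ determines lengths of the $r-1$ edges of $\sT$ that are not leaves,
including the root edge. Let $d_{ij}$ be the length of the common part of the paths from the
root to $i$ and to $j$. The condition at the leaf $i$ reads
\[
\operatorname{ev}_i(a,d):=x_0+a\xi+\sum_{j\ne i}d_{ij}m_j\in F_i .
\]
Allow the root edge any real length. The vectors $(d_{ij})$ for all trees then form a
unimodular fan $\mathcal B$ of dimension $r-1$ with weights one. It is the Bergman fan of the
complete graph \cite{AK}, that is, the tropicalization of the linear space
$\{(\zeta_i-\zeta_j)_{i<j}\}$.

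Each tree with $N_\sT(\xi)\ne0$ thus gives its own transverse intersection point of the corner
loci of the $r$ convex functions $\psi_i\circ\operatorname{ev}_i$ on $\RR\times\mathcal B$. Its multiplicity
is the absolute value of the determinant of the functions $n_i\circ\operatorname{ev}_i$ with respect to $a$
and the edge lengths. This determinant is $\pm N_\sT(\xi)$, compare \cite{MR}. Indeed, Laplace
expansion along the leaves of $\sT_1$ and induction give
$\pm\big(N_{\sT_1}(\xi)N_{\sT_2}(m_J)-N_{\sT_1}(m_J)N_{\sT_2}(\xi)\big)$.

We now use the intersection of piecewise affine functions with tropical cycles \cite{AR},
with real weights. It is commutative and additive, and convex functions preserve
effectivity. So our sum is at most the degree of
$\prod_i(\psi_i\circ\operatorname{ev}_i)\cdot(\RR\times\mathcal B)$. On an effective curve, the degree of a
function is the weighted sum of its slopes on the unbounded edges. Hence the degree does
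not decrease if we replace the factors, one at a time, by convex functions with larger
recession functions. After subtracting a linear function from $\psi_i$, we may replace
$\psi_i\circ\operatorname{ev}_i$ by
\[
\|\psi_i\|\Big(|a|+\sum_{j\neq i}|m_j|\,|d_{ij}|\Big).
\]
A product of the absolute values of $r$ coordinates has degree $2^r$ times the degree of the
corresponding coordinate projection. For a tropicalized linear space the latter is $0$ or
$1$, since tropicalization commutes with push-forward \cite{ST}. Expanding the product
gives \eqref{Eqn: Bezout}.
\end{proof}

Now let $U\subset M_\RR$ be open. Suppose that coefficients $c_p(x)\in A$ and real numbers $o_p(x)$
are given at the points of depth one in $U$. For each $p$ they are to be constant on the
members of a finite family of rational polyhedra, with $c_p=0$ elsewhere, and $o_p(x)\ge0$
where $c_p(x)\neq0$. Give each label a number $o_i\ge0$. Assume that only finitely many
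multisets have given $p_I$ and bounded $o_I$.

\begin{proposition}\label{Prop: comparison}
Suppose that for each pair $(x,p)$ with $c_p(x)\ne0$ and $o_p(x)\le k_0$, a segment in $U$ is
chosen from $x$ to a point $x'\in x+\RR_{\ge0}m$ of depth one, such that:
\begin{enumerate}
\item[(a)] either $c_p(x')=0$, or $c_p$ is dominated at $x'$ by the sum of the $\psi_i$ with $p_i=p$
and $o_i\le o_p(x)$;
\item[(b)] at each joint on the segment \eqref{Eqn: joint} holds, and its non-zero terms with
$r\ge2$ satisfy $\sum_jo_{p_j}(\forr_j)\le o_p(x)$;
\item[(c)] the passage from $(x,p)$ to a factor of such a term cannot be repeated
indefinitely.
\end{enumerate}
Then for all these pairs,
\[
|c_p(x)|\le\sum_{p_I=p,\ o_I\le o_p(x)}\bar c_I(x).
\]
\end{proposition}

\begin{proof}
We use the induction provided by (c). The difference $c_p(x)-c_p(x')$ is the sum of the terms
with $r\ge2$ in \eqref{Eqn: joint} over finitely many joints. Insert the bounds for the factors.
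The numbers $\mathsf N$ are non-negative, and the $\bar c_I$ satisfy \eqref{Eqn: joint} with the same
$\mathsf N$. So by (b), the contribution of a joint is at most the sum of the jumps there of those
$\bar c_I$ with $|I|\ge2$, $p_I=p$ and $o_I\le o_p(x)$. All jumps of $\bar c_I$ are non-negative, so
along the segment they add up to at most $\bar c_I(x)$. Finally, $\bar c_{\{i\}}$ is constant on
the segment, so (a) bounds $c_p(x')$ by the terms with $|I|=1$.
\end{proof}

\end{appendix}

\end{document}
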